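\documentclass{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Def}[Th]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\begin{document}

\title{Long cycles above closed curves in random coverings of a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two, and let $\varphi$ be a uniform random homomorphism from $\Gamma$ to $S_n$. We show that, if $\gamma\neq 1$ is not a proper power, then $\varphi(\gamma)$ is asymptotically uniform in total variation, on $S_n$ or on $A_n$. Earlier results on this model describe the short cycles of $\varphi(\gamma)$. More precisely, for any finite family of distinct primitive closed curves, with arbitrary crossings, we find the asymptotic number of coverings in which they have prescribed cycle types with at most $n^{\eps}$ parts. The types behave independently, apart from the parity conditions imposed by homology. For instance, a primitive curve which is nonzero in homology modulo $2$ has a connected preimage with probability asymptotic to $1/n$. The proof cuts the surface into pairs of pants adapted to the curves, and bounds the resulting contraction of tensors uniformly over all irreducible characters.
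\end{abstract}

\begin{keyword}
Long Cycles, Factorizations of Permutations, Random Coverings, Surface Groups
\end{keyword}
\maketitle

\section{Introduction}

A factorization of a long cycle into two permutations describes a covering of a pair of pants in which one boundary curve has a connected preimage. When a second boundary curve is required to have a connected preimage, there is an exact count in terms of Stirling numbers, due to J.H.~Kwak and J.~Lee, D.~Zagier and R.~Stanley \cite{KL,Zag,Sta}. It shows that, for odd $n$, the product of two random long cycles of $S_n$ is long with probability $2/(n+1)$. V.~F\'eray and E.A.~Vassilieva \cite{FV} refined this count. They proved that, for a random permutation $\beta$ whose cycles are colored with $p$ colors, each color covering a prescribed number of points, $(1\ 2\ \ldots\ n)\beta^{-1}$ is long with probability $1/(n-p+1)$.

For small $p$, these probabilities are close to $2/n$ and $1/n$, the values for a uniform element of $A_n$ and of $S_n$. A similar uniformity holds for the faces of random maps \cite{Gam,CP}. In all these cases the curves are simple and disjoint, so that the Frobenius character formula applies. We ask whether the phenomenon persists for arbitrary curves, on a surface without boundary.

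Fix a closed orientable surface $\Sigma$ of genus $g\geq 2$, with fundamental group
\[
\Gamma=\langle a_1,b_1,\dots,a_g,b_g \mid [a_1,b_1]\cdots[a_g,b_g]\rangle .
\]
Let $\varphi$ be a uniform random element of $\Hom(\Gamma,S_n)$, that is, a random covering of $\Sigma$ with $n$ labeled sheets. The cycles of $\varphi(\gamma)$ correspond to the closed lifts of the curve $\gamma$. The generators of $\Gamma$ are not sent to independent permutations, which makes the model hard to analyze. The following result is due to M.~Magee and D.~Puder for the mean, and to D.~Puder and T.~Zimhoni for the limit law.

\begin{Th}[\cite{MP,PZ}]\label{th:known}
Let $\gamma\in\Gamma$ be neither trivial nor a proper power. The mean number of fixed points of $\varphi(\gamma)$ is $1+O(1/n)$. For fixed $m$, its number of cycles of length $m$ converges in law to a Poisson variable of mean $1/m$.
\end{Th}

The short cycles of distinct curves are asymptotically independent \cite{PZ,Mao}. The model converges strongly \cite{MPvH}, and E.~Cassidy has recently given another approach to the mean number of fixed points \cite{Cas26}. For free groups, Theorem~\ref{th:known} goes back to A.~Nica \cite{Nica}, and much finer estimates are known for stable characters \cite{HP,Cas24}. These results do not decide whether $\varphi(\gamma)$ has a cycle of length proportional to $n$. We prove the following.

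\begin{Th}\label{th:one}
Let $\gamma\in\Gamma$ be neither trivial nor a proper power. Put $G_n=A_n$ if $\gamma$ is zero in $H_1(\Sigma;\ZZ/2)$, and $G_n=S_n$ otherwise. There is $\eps>0$ such that the law of $\varphi(\gamma)$ is at total variation distance $O(n^{-\eps})$ from the uniform law on $G_n$. Moreover, whenever $G_n$ contains the long cycles,
\[
\PP\big(\varphi(\gamma)\text{ is a long cycle}\big)=\frac{[S_n:G_n]+O(n^{-\eps})}{n}.
\]
\end{Th}

In particular, the cycle lengths of $\varphi(\gamma)$, sorted and divided by $n$, converge to the Poisson--Dirichlet law of parameter $1$. Our main theorem is finer: it treats several curves at once, and each cycle type separately.

\begin{Def}
A family $(\gamma_1,\dots,\gamma_k)$ in $\Gamma$, or in a free group, is \emph{admissible} if no $\gamma_j$ is trivial or a proper power, and $\gamma_i$ is not conjugate to $\gamma_j^{\pm1}$ for $i\ne j$.

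A \emph{parity relation} is a subset $J$ of $\{1,\dots,k\}$, possibly empty, such that $\prod_{j\in J}\gamma_j$ is zero in homology modulo $2$. We denote by $\kappa$ the number of parity relations. Partitions $\mu^1,\dots,\mu^k$ of $n$ are \emph{compatible} if $\prod_{j\in J}\sgn(\mu^j)=1$ for every parity relation $J$.
\end{Def}

Here $\sgn(\mu)$ is the sign of a permutation of type $\mu$. As usual, $n!/z_\mu$ denotes the number of such permutations. For a hyperbolic metric on $\Sigma$, an admissible family is just a family of distinct primitive closed geodesics. The types of the $\varphi(\gamma_j)$ are always compatible.

\begin{Th}[Main result]\label{th:main}
Let $(\gamma_1,\dots,\gamma_k)$ be an admissible family in $\Gamma$. There is $\eps>0$ such that, uniformly over all compatible partitions $\mu^1,\dots,\mu^k$ of $n$ having at most $n^{\eps}$ parts each,
\[
\PP\big(\varphi(\gamma_j)\text{ has type }\mu^j\text{ for all }j\big)
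=\frac{\kappa+O(n^{-\eps})}{z_{\mu^1}\cdots z_{\mu^k}} .
\]
\end{Th}

Thus, for large $n$, all these types are realized by coverings of $\Sigma$. They also carry almost all the probability.

\begin{Th}[Corollary]\label{th:tv}
The joint law of the types of $\varphi(\gamma_1),\dots,\varphi(\gamma_k)$ is at total variation distance $O(n^{-\eps})$ from the law of the types of $k$ independent uniform permutations, conditioned on being compatible.
\end{Th}

To see this, note that for $n\geq2$ the second law gives mass $\kappa/(z_{\mu^1}\cdots z_{\mu^k})$ to each compatible tuple. Write $\mathrm{cyc}(\sigma)$ for the number of cycles of $\sigma$. The mean of $2^{\mathrm{cyc}}$ on $S_n$ is $n+1$, so the second law gives mass at most $\kappa k(n+1)2^{-n^\eps}$ to the tuples which Theorem~\ref{th:main} does not cover. On the other tuples the two laws have ratio $1+O(n^{-\eps})$, and Theorem~\ref{th:tv} follows. Theorem~\ref{th:one} follows from the case $k=1$ of Theorems~\ref{th:main} and~\ref{th:tv}, because the law of $\varphi(\gamma)$ is invariant under conjugation.

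\begin{Rem}
Some bound on the number of parts is necessary. For $g=2$, equations \eqref{eq:count} and \eqref{eq:LS} below show that $n!\,\PP(\varphi(a_1)=1)$ is asymptotic to half the number of partitions of $n$. Our exponent $\eps$ is small and depends on the curves; we make no attempt to optimize it.
\end{Rem}

Theorem~\ref{th:main} rests on an estimate which holds for all irreducible characters. Throughout the paper, integrals and norms $\|\cdot\|_p$ on powers of $S_n$ refer to the uniform probability measure.

\begin{Th}\label{th:char}
Let $(\gamma_1,\dots,\gamma_k)$ be an admissible family in $\Gamma$. There are an integer $L\geq1$ and constants $C>0$ and $0<c\leq1$ such that, for all $n$ and all irreducible characters $\chi_1,\dots,\chi_k$ of $S_n$,
\[
\Big|\,\EE\prod_{j=1}^k\chi_j(\varphi(\gamma_j))\Big|\leq C\,M^{3L/2}\,D^{-c},
\]
where $M=\max_j\|\chi_j\|_{6L}$ and $D=\max_j\chi_j(1)$.
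\end{Th}

The proof does not use Theorem~\ref{th:known}. It uses two classical facts about the sum $\zeta_n(s)=\sum_\chi\chi(1)^{-s}$ over the irreducible characters of $S_n$. The first is the formula of Frobenius, Hurwitz and Mednykh, and the second is a theorem of M.~Liebeck and A.~Shalev (see \cite{LS} for both):
\begin{gather}
|\Hom(\Gamma,S_n)|=n!^{\,2g-1}\,\zeta_n(2g-2),\label{eq:count}\\
\zeta_n(s)=2+O(n^{-s})\quad\text{for each fixed }s>0.\label{eq:LS}
\end{gather}

Several ideas are borrowed from other contexts. The twisting in Section~\ref{sect:formulation} is modeled on G.~Baumslag's proof that surface groups are residually free \cite{Bau}. In Section~\ref{sect:words}, ordering the corners of a word is inspired by the stackings of L.~Louder and H.~Wilton \cite{LW}. Logarithms of dimensions are used there as entropies, as in \cite{CSW}, and Lemma~\ref{lem:descent} is a norm minimization in the spirit of G.~Kempf and L.~Ness \cite{KN}. The cutting and gluing formulas are those of two-dimensional gauge theory \cite{Wit}.
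\medskip

\noindent{\em Outline of the paper.} In Section~\ref{sect:formulation}, we cut $\Sigma$ into pairs of pants which the curves cross in the simplest possible way. Section~\ref{sect:words} treats the model in which the crossings carry independent permutations. Section~\ref{sect:gluing} compares the true model with that one and proves Theorem~\ref{th:char}. In Section~\ref{sect:link}, a count of colored permutations controls the factor $M$, and Theorem~\ref{th:main} follows.

\section{Combinatorial formulation of Theorem \ref{th:char}}\label{sect:formulation}

\subsection{Hexagons, seams and cuffs}

Choose a connected trivalent graph $X$ with $2g-2$ vertices and without loops, for instance a cycle in which every second edge is doubled. Thicken it to an oriented surface $S$ with boundary. One segment across each edge of $X$ cuts $S$ into hexagons, one for each vertex. We identify $\Sigma$ with the surface obtained by gluing $S$ to a mirror copy $S'$ along $\partial S$.

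In this way $\Sigma$ becomes a map with hexagonal faces. The edges contained in $\partial S$ are called \emph{seams}. There are $r=6g-6$ of them, and we orient them like $\partial S$. The other edges are called \emph{half-cuffs}. A half-cuff and its mirror image form a closed curve, called a \emph{cuff}. A hexagon and its mirror image form a \emph{pair of pants}, which has three seams and three cuffs. As $X$ has no loops, each cuff borders two different pairs of pants.

\begin{Def}
A \emph{seam path} is a closed edge path $e_1u_1\cdots e_mu_m$ with $m\geq1$, where each $e_i$ is a seam traversed in either direction, each $u_i$ is empty or a half-cuff, and cyclically consecutive seams lie in different pairs of pants. Its \emph{word} is $e_1\cdots e_m$, seen in the free group generated by the seams.
\end{Def}

This word is cyclically reduced and has length at least $2$. A letter is called positive or negative according to the direction in which its seam is traversed. Two consecutive letters of the same sign are consecutive edges of $\partial S$, with nothing between them. Between two consecutive letters of opposite signs, the path follows one of the two halves of their common cuff.

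\subsection{Moving the curves to seam paths}

\begin{Prop}\label{prop:seam}
Let $(\gamma_1,\dots,\gamma_k)$ be admissible in $\Gamma$. Some homeomorphism of $\Sigma$ sends these curves, up to free homotopy, to seam paths whose words form an admissible family in the free group.
\end{Prop}

\begin{proof}
\emph{Step 1: crossing $\partial S$.} Fix a hyperbolic metric, a component $a$ of $\partial S$ and a pseudo-Anosov homeomorphism $f$. By Thurston's theory (see \cite{CB,FM}), the geodesics homotopic to $f^N(a)$ converge projectively to a measured lamination without closed leaves, whose complementary regions are ideal polygons. Every closed geodesic crosses this lamination transversally, and hence crosses the geodesic of $f^N(a)$ when $N$ is large. After applying $f^{-N}$, we may therefore assume that no $\gamma_j$ is homotopic to a curve disjoint from $\partial S$.

Let $\gamma$ be one of the curves, drawn with as few crossings with $\partial S$ as possible. It is a concatenation $\alpha_1\cdots\alpha_{2m}$, with $m\geq1$, of arcs lying alternately in $S$ and in $S'$. By minimality, no $\alpha_i$ is homotopic in its half, with fixed endpoints, to a path in $\partial S$. Sliding the endpoints along $\partial S$, we may assume that they are vertices of the map.

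\emph{Step 2: twisting.} Apply $2N$ Dehn twists along each component of $\partial S$. For a suitable direction of twisting, $\gamma$ becomes $\beta_1\cdots\beta_{2m}$, where
\[
\beta_i=a^{-N}\alpha_i\,b^{N}\ \text{ if }\alpha_i\subset S,
\qquad
\beta_i=a^{N}\alpha_i\,b^{-N}\ \text{ if }\alpha_i\subset S'.
\]
Here $a$ and $b$ are the positively oriented loops of $\partial S$ based at the start and at the end of $\alpha_i$. Each half of $\Sigma$ retracts onto $X$, the half-cuffs going to midpoints of edges. Removing the backtracks from the image of $\beta_i$ in $X$, we replace $\beta_i$ by a homotopic edge path in the same half, whose consecutive seams lie in different hexagons.

Let us describe this path. The universal cover of $S$ is a thickened tree, and a lift of $\alpha_i$, or of its mirror image, joins two different boundary lines. Every oriented edge of the tree is followed by exactly one positively oriented boundary line. Hence the positive rays of our two lines go to different ends of the tree, and so do their negative rays. The amount of cancellation in $\beta_i$ is therefore bounded independently of $N$.

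Consequently, if $\alpha_i\subset S$, the word of $\beta_i$ consists of a stretch of negative letters left over from $a^{-N}$, a central part independent of $N$, and a stretch of positive letters left over from $b^N$. If $\alpha_i\subset S'$, the signs are exchanged. The lengths of the stretches tend to infinity with $N$. At the junction of $\beta_i$ and $\beta_{i+1}$ the path continues along $\partial S$, so the concatenation is a seam path.

\emph{Step 3: the word determines the path.} Fix $N_0\geq1$ larger than the lengths of all central parts, for all the curves. Then choose $N$ so that all stretches have length at least $N_0$. A \emph{run} in a cyclic word is a maximal block of letters of the same sign having length at least $N_0$.

Every junction lies in a run. No run fits in a central part, so every run contains a junction. Successive junctions give runs of opposite signs. Thus, at a change of sign in the word, the path uses the half-cuff in $S$ if the next run is positive, and the half-cuff in $S'$ otherwise. Equivalently, it uses the half-cuff in $S$ exactly when the previous run is negative.

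This rule recovers each of our paths from its word, and it commutes with rotation and with inversion. So a periodic word would come from a periodic path. Likewise, two words equal up to rotation and inversion would come from paths equal up to rotation and inversion. Both are excluded, as $(\gamma_1,\dots,\gamma_k)$ is admissible.
\end{proof}

\subsection{An integral formula}\label{subsect:integral}

The law of $\varphi$ is invariant under $\Aut(\Gamma)$. To prove Theorem~\ref{th:char}, we may thus assume that the $\gamma_j$ are seam paths whose words $w_1,\dots,w_k$ form an admissible family. We take for $L$ the total length of these words.

Label each oriented edge of the map by a permutation, opposite orientations receiving inverse labels. Write $s$ for the labels of the seams and $y$ for those of the half-cuffs. Let $\reg=\sum_\chi\chi(1)\chi$, which equals $n!$ at the identity and $0$ elsewhere. A pair of pants $P$ sees three labels $s_P=(s_1,s_2,s_3)$ and six labels $y_P=(y_i,y_i')_{i\le 3}$. We number and orient them so that the function
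\[
f(s_P,y_P)=\reg(s_1y_1s_2y_2s_3y_3)\,\reg(s_1y'_1s_2y'_2s_3y'_3)
\]
is nonzero exactly when the product around both hexagons of $P$ is the identity.

A labeling with trivial product around every face defines a homomorphism from $\Gamma$ to $S_n$. Each homomorphism comes from $n!^{\,v-1}$ labelings, where $v$ is the number of vertices of the map. Euler's formula and \eqref{eq:count} give
\[
Z:=\iint\prod_Pf(s_P,y_P)\,ds\,dy=\zeta_n(2g-2)\geq1 .
\]
Let $w_j(s,y)$ be the product of the labels along $\gamma_j$, and put $W(s,y)=\prod_j\chi_j(w_j(s,y))$. Then
\begin{equation}\label{eq:integral}
Z\cdot\EE\prod_j\chi_j(\varphi(\gamma_j))=\iint W(s,y)\prod_Pf(s_P,y_P)\,ds\,dy .
\end{equation}
For fixed $y$, the expression $w_j(s,y)$ is the word $w_j$ with constant permutations inserted between its letters.

\section{Words with constants in independent permutations}\label{sect:words}

This section bounds the integral over $s$ when the factors $f$ are absent.

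\begin{Prop}\label{prop:free}
Let $w_1,\dots,w_k$ be cyclically reduced words of total length $L$, forming an admissible family in a free group of rank $r$. Let $\widetilde w_j$ be obtained by inserting an arbitrary element of $S_n$ after each letter of $w_j$. Let $\chi_1,\dots,\chi_k$ be irreducible characters and $D=\max_j\chi_j(1)$. For each generator $x$, put $\eta_x=\prod_j\chi_j^{\,n(x,j)}$, where $n(x,j)$ counts the letters $x^{\pm1}$ in $w_j$. Then, with $K=\prod_x\int\eta_x$,
\[
\Big|\int_{S_n^r}\prod_j\chi_j(\widetilde w_j(s))\,ds\Big|\leq 2\sqrt L\;K^{3/2}\,D^{-1/(128L^2)}.
\]
\end{Prop}

All representations below are real and orthogonal. Recall that the irreducible real representations of $S_n$ are absolutely irreducible.

\subsection{A contraction of invariant tensors}

Let $E_x$ be the set of all occurrences of $x^{\pm1}$ in the words. A letter $e$ of $w_j$ carries the representation $V_e$ of character $\chi_j$, with a fixed orthonormal basis. It has two \emph{ends}, a tail and a head. The tail is on the left for a letter $x$, and on the right for a letter $x^{-1}$.

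A \emph{slot} is a pair $h=(x,\text{tail})$ or $h=(x,\text{head})$, and $\bar h$ is the other slot of the same generator. Each end belongs to one slot. A \emph{corner} is the pair of facing ends of two cyclically consecutive letters. As the words are cyclically reduced, the two ends of a corner belong to different slots.

Let $I_x$ be the space of invariant vectors in $\bigotimes_{e\in E_x}V_e$, so that $K=\prod_x\dim I_x$. We write $I_h=I_x$ for both slots $h$ of $x$. Expand the traces $\chi_j(\widetilde w_j(s))$ in coordinates, with one index for each end. A letter of $E_x$, whatever its sign, contributes the entry of the matrix of $s_x$ whose row is the index of its tail and whose column is the index of its head. A corner $v$ contributes an entry of the orthogonal matrix $O_v$ of the constant inserted there.

This leads to a multilinear form in $2r$ vectors $\psi_h\in I_h$:
\[
\Phi\big((\psi_h)_h\big)=\sum_{\mathbf a}\ \prod_h\psi_h(\mathbf a_h)\prod_vO_v(\mathbf a_v).
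\]
The sum is over all choices $\mathbf a$ of indices, and $\mathbf a_h$ and $\mathbf a_v$ are the indices of the ends in the slot $h$ and in the corner $v$.

For any multilinear form on the spaces $I_h$, we write $\|\Phi\|$ for the Euclidean norm of its array of coefficients in orthonormal bases. We write $\Tr\Phi$ for the sum of the $K$ coefficients in which the two slots of each generator receive the same basis vector. Thus
\begin{equation}\label{eq:trace}
|\Tr\Phi|\leq\sqrt K\,\|\Phi\| .
\end{equation}
The average over $s_x$ of its action on $\bigotimes_{e\in E_x}V_e$ is the orthogonal projection onto $I_x$. Hence the integral in Proposition~\ref{prop:free} equals $\Tr\Phi$. The proposition is clear if $K=0$ or $D=1$, and we exclude these cases.

\subsection{An estimate at one corner}

For $A\subset E_x$, let $H_A$ be the operator on $\bigotimes_{e\in A}V_e$ which multiplies the isotypic component of each irreducible representation $U$ by $\log\dim U$. Extend it by the identity on the other factors. It is symmetric and commutes with the diagonal action of $S_n$, so it preserves $I_x$. For $e\in E_x\setminus A$, consider the symmetric operator
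\[
\Delta(e|A)=H_{A\cup\{e\}}-H_A\qquad\text{on }I_x .
\]
An invariant vector involves only the $V_e$-isotypic part of the product of the factors other than $V_e$. Therefore
\begin{equation}\label{eq:extreme}
\Delta(e|\emptyset)=(\log\dim V_e)\Id,\qquad \Delta(e|E_x\setminus\{e\})=-(\log\dim V_e)\Id .
\end{equation}

Choose a total order on the corners. Each slot $h$ of $x$ then orders $E_x$, according to the corners of the ends lying in $h$. To the end of $e$ in $h$, we attach the operator $\Delta(e|A)$ on $I_h$, where $A$ is the set of letters preceding $e$ in this order.

\begin{Lem}\label{lem:order}
Each $I_h$ has an orthonormal basis of common eigenvectors of the operators attached to its ends, with the following property. If every $\psi_h$ is a basis vector, and $\Delta_v,\Delta'_v$ are the eigenvalues at the two ends of the corner $v$, then
\[
\big|\Phi\big((\psi_h)_h\big)\big|\leq\exp\Big(-\frac14\sum_v|\Delta_v-\Delta'_v|\Big).
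\]
In particular $\|\Phi\|\leq K$.
\end{Lem}

\begin{proof}
Let $e_1<\dots<e_p$ be the letters of a slot. Start from the trivial representation $U_0$. For $t=1,\dots,p$, split each space $U_{t-1}\otimes V_{e_t}$ obtained so far into orthogonal irreducible subspaces $U_t$. The chains $U_0,\dots,U_p$ in which $U_p$ is trivial give an orthonormal basis of $I_h$. The vector $\psi$ of such a chain is an eigenvector of $\Delta(e_t|\{e_1,\dots,e_{t-1}\})$, with eigenvalue $\log(\dim U_t/\dim U_{t-1})$. These eigenvalues add up to $0$.

Let $A_t(a):U_t\to U_{t-1}$ be the components of the inclusion $U_t\subset U_{t-1}\otimes V_{e_t}$ in the basis of $V_{e_t}$. Then $\psi(a_1,\dots,a_p)=A_1(a_1)\cdots A_p(a_p)$, and
\begin{equation}\label{eq:CG}
\sum_aA_t(a)^{T}A_t(a)=\Id,\qquad \sum_aA_t(a)A_t(a)^{T}=\frac{\dim U_t}{\dim U_{t-1}}\Id .
\end{equation}
The first identity says that the inclusion is an isometry. The second sum is a partial trace of the projection onto $U_t$. It commutes with $S_n$, so it is scalar, and its trace is $\dim U_t$.

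Insert these matrix products into $\Phi$, and sum over the indices one corner at a time. We get $\Phi((\psi_h)_h)=\prod_vT_v$, a product of linear maps taken in the order of the corners. Here $T_v$ acts on a tensor product of spaces $U_t$, one for each slot. It is the identity on all slots except the two slots of $v$, where it has the form
\[
\sum_{a,b}O_v(a,b)\,A(a)\otimes B(b)=\sum_aA(a)\otimes B'(a).
\]
As $O_v$ is orthogonal, the maps $B'(a)$ satisfy the same identities \eqref{eq:CG} as the maps $B(b)$.

Multiplying a row of operators by a column gives, in operator norm,
\[
\Big\|\sum_aX_aY_a\Big\|_{\rm op}^2\leq\Big\|\sum_aX_aX_a^T\Big\|_{\rm op}\Big\|\sum_aY_a^TY_a\Big\|_{\rm op}.
\]
Apply this to the two factorizations $A\otimes B'=(A\otimes\Id)(\Id\otimes B')=(\Id\otimes B')(A\otimes\Id)$. By \eqref{eq:CG},
\[
\|T_v\|_{\rm op}\leq\exp\Big(\frac{\min(\Delta_v,\Delta_v')}2\Big)
=\exp\Big(\frac{\Delta_v+\Delta'_v}4-\frac{|\Delta_v-\Delta'_v|}4\Big).
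\]
The terms $\Delta_v+\Delta'_v$ add up to $0$, which proves the inequality. Finally, $\Phi$ has $K^2$ coefficients, each of modulus at most $1$.
\end{proof}

\subsection{Following a word}

We now prove Proposition~\ref{prop:free}, using Lemma~\ref{lem:descent} from the next paragraph. Put $m=2L$. Choose $j$ with $\chi_j(1)=D$, and let $e_0,\dots,e_m$ be successive letters of the cyclic word $w_j$. Let $h_i$ be the slot of the right end of $e_i$. The corner between $e_i$ and $e_{i+1}$ has its ends in the slots $h_i$ and $\bar h_{i+1}$, which are different.

Let $A_0$ be the set of all letters other than $e_0$ having the same generator as $e_0$. Given $A_i$, let $A_{i+1}$ be the set of letters whose end in $\bar h_{i+1}$ forms a corner with the end in $h_i$ of a letter of $A_i$. By induction, $e_i\notin A_i$.

We claim that $A_m$ is empty. Otherwise, starting from a letter of $A_0$ and reading some $w_{j'}$ in one of its two directions, we would spell the word $e_0\cdots e_m$. This word would have periods $|w_j|$ and $|w_{j'}|$, and length larger than their sum. By the theorem of Fine and Wilf \cite{FW}, their greatest common divisor would be a period too. As neither word is a proper power, a rotation of $w_{j'}^{\pm1}$ would equal the rotation of $w_j$ starting at $e_0$. Admissibility gives $j'=j$. The direction is the forward one, because no nontrivial element of a free group is conjugate to its inverse. The starting letter is then $e_0$, since $w_j$ is not a proper power. This contradicts $e_0\notin A_0$.

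Put $\tau=(\log D)/m$. Let $F_i\subset I_{h_i}$ be the span of the eigenvectors of $\Delta(e_i|A_i)$ with eigenvalue at most $-\log D+i\tau$. By \eqref{eq:extreme},
\[
F_0=I_{h_0},\qquad F_m=\{0\}.
\]

Fix $i<m$ and order the corners as follows. First come the corners containing the end in $h_i$ of a letter of $A_i$, then the corner between $e_i$ and $e_{i+1}$, then all the others. The operators attached to the two ends of the middle corner are $\Delta(e_i|A_i)$ and $\Delta(e_{i+1}|A_{i+1})$. If the basis vectors of Lemma~\ref{lem:order} satisfy
\begin{equation}\label{eq:restrict}
\psi_{h_i}\in F_i\qquad\text{and}\qquad\psi_{\bar h_{i+1}}\in F_{i+1}^{\perp},
\end{equation}
then the two eigenvalues differ by more than $\tau$. Hence the restriction of $\Phi$ defined by \eqref{eq:restrict} has norm at most $Ke^{-\tau/4}$.

Lemma~\ref{lem:descent} now applies to $\Phi/K$ with $\delta=D^{-1/(4m)}$. It gives
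\[
|\Tr\Phi|\leq\sqrt{2m}\,K^{3/2}D^{-1/(32m^2)},
\]
which is Proposition~\ref{prop:free}.\qed

\subsection{A technical lemma}

The projections onto the spaces $F_i$ need not commute, so the $m$ estimates above cannot be combined in a single basis. The next lemma combines them by rescaling.

\begin{Lem}\label{lem:descent}
Let $\Phi$ be any multilinear form on the spaces $I_h$ with $\|\Phi\|\leq1$. Let $h_0,\dots,h_m$ be slots with $h_i\neq\bar h_{i+1}$, and let $F_i\subset I_{h_i}$ be subspaces with $F_0=I_{h_0}$ and $F_m=\{0\}$. Assume that, for each $i<m$, the restriction \eqref{eq:restrict} of $\Phi$ has norm at most $\delta$, where $0<\delta\leq1$. Then
\[
|\Tr\Phi|\leq\sqrt{2mK}\;\delta^{1/(8m)} .
\]
\end{Lem}

\begin{proof}
Put $\theta=1/(2m)$. We first describe an operation which applies whenever $\delta^2\leq\theta\|\Phi\|^2$.

Let $p_i$ be the proportion of $\|\Phi\|^2$ carried by the restriction $\psi_{h_i}\in F_i$. Let $q_i$ be the proportion carried by the restriction $\psi_{\bar h_i}\in F_i$. As $h_i\ne\bar h_{i+1}$, the difference $p_i-q_{i+1}$ is at most the proportion carried by \eqref{eq:restrict}, and hence at most $\theta$. Since
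\[
1=p_0-q_m=\sum_{i=0}^{m-1}(p_i-q_{i+1})+\sum_{i=1}^{m-1}(q_i-p_i),
\]
there is an index $i$ with $q_i-p_i\geq\theta$.

Let $g_{h_i}$ be the operator equal to $e^{\theta/2}$ on $F_i$ and to $1$ on $F_i^\perp$. Put $g_{\bar h_i}=g_{h_i}^{-1}$, and $g_h=\Id$ for the other slots. Define
\[
\Phi'\big((\psi_h)_h\big)=\Phi\big((g_h\psi_h)_h\big),\qquad F'_l=g_{h_l}^{-1}F_l\quad(0\le l\le m).
\]
Computing in a basis adapted to $F_i$, we see that $\Tr\Phi'=\Tr\Phi$. The $g_h$ are symmetric, so $(F'_l)^\perp=g_{\bar h_l}^{-1}(F_l^\perp)$. Their tensor product has operator norm at most $e^{\theta/2}$. Therefore the restrictions \eqref{eq:restrict} of $\Phi'$, taken with the spaces $F_l'$, have norm at most $e^{\theta/2}\delta$.

In the same adapted basis, the square of each coefficient of $\Phi$ is multiplied by $e^{\theta\omega}$, where
\[
\omega=\mathbf 1(\psi_{h_i}\in F_i)-\mathbf 1(\psi_{\bar h_i}\in F_i)\in\{-1,0,1\}.
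\]
The mean of $\omega$, weighted by the squares of the coefficients, is $p_i-q_i\leq-\theta$. By convexity, $e^{\theta\omega}\leq\cosh\theta+\omega\sinh\theta$. Thus
\[
\frac{\|\Phi'\|^2}{\|\Phi\|^2}\leq\cosh\theta-\theta\sinh\theta\leq1-\frac{\theta^2}2\leq e^{-\theta^2/2}.
\]

We try to perform this operation $T=\lceil\theta^{-1}\log(1/\delta)\rceil$ times, the bound $\delta$ being replaced by $e^{t\theta/2}\delta$ after $t$ steps. If all steps are possible, the last form has norm at most $e^{-T\theta^2/4}\leq\delta^{\theta/4}$. If we are stopped after $t<T$ steps, the current form has norm less than $\theta^{-1/2}e^{t\theta/2}\delta\leq\theta^{-1/2}\delta^{1/2}$. In both cases, some form of norm at most $\theta^{-1/2}\delta^{\theta/4}$ has the same trace as $\Phi$. We conclude with \eqref{eq:trace}.
\end{proof}

\section{Gluing the pairs of pants}\label{sect:gluing}

We return to the notation of paragraph~\ref{subsect:integral}. For a seam $x$, let $R_x$ be the representation $\bigotimes_{e\in E_x}V_e$, whose character is $\eta_x$. We have $M\geq1$, and H\"older's inequality gives
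\begin{equation}\label{eq:eta}
\|\eta_x\|_2\leq\|\eta_x\|_6\leq M^{|E_x|}.
\end{equation}
The norm of a matrix will be the Euclidean norm of its entries.

\subsection{Doubling a pair of pants}

Fix a pair of pants $P$. For a triple $\nu=(\nu_1,\nu_2,\nu_3)$ of irreducible characters, with representations $\rho_{\nu_i}$, put
\[
\widehat f(\nu,y_P)=\int f(s_P,y_P)\,\rho_{\nu_1}(s_1)\otimes\rho_{\nu_2}(s_2)\otimes\rho_{\nu_3}(s_3)\,ds_P .
\]

\begin{Lem}\label{lem:double}
With $\xi$ and $\xi'$ running over the irreducible characters,
\[
\int\|\widehat f(\nu,y_P)\|^2\,dy_P=\sum_{\xi,\xi'}\frac1{\xi(1)\xi'(1)}\prod_{i=1}^3\int\xi\,\xi'\,\nu_i .
\]
\end{Lem}

\begin{proof}
The left-hand side is the integral of $f(s_P,y_P)f(\tilde s_P,y_P)\prod_i\nu_i(t_i)$ over $s_P$, $\tilde s_P$ and $y_P$, where $t_i=s_i\tilde s_i^{-1}$. Integrating over $y_3$ gives
\begin{multline*}
\int\reg(s_1y_1s_2y_2s_3y_3)\reg(\tilde s_1y_1\tilde s_2y_2\tilde s_3y_3)\,dy_3\\
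=\reg\big(s_1y_1s_2\,y_2t_3y_2^{-1}\,\tilde s_2^{-1}y_1^{-1}\tilde s_1^{-1}\big).
\end{multline*}
By Schur's lemma, the average of $\rho_\xi(yty^{-1})$ over $y$ is the scalar $\xi(t)/\xi(1)$. Averaging over $y_2$ and then over $y_1$, we obtain the Frobenius sum
\[
\sum_\xi\frac{\xi(t_1)\xi(t_2)\xi(t_3)}{\xi(1)} .
\]
The variables $y_i'$ give the same sum. It remains to integrate over the $t_i$, which are independent and uniform.
\end{proof}

Let $Y\geq1$ be a threshold, and put $Q=\sum_{\xi(1)\leq Y}\xi(1)\xi$. Split $f=f^{\lo}+f^{\hi}$, where
\[
f^{\lo}(s_P,y_P)=\int f(u_P,y_P)\prod_{i=1}^3Q(s_iu_i^{-1})\,du_P .
\]
Thus $f^{\lo}$ keeps the coefficients $\widehat f(\nu,y_P)$ with $\max_i\nu_i(1)\leq Y$, and $f^{\hi}$ keeps the others. For $*\in\{\lo,\hi\}$, define
\[
T_P^{*}(y_P)=\int f^{*}(s_P,y_P)\bigotimes_{x\in P}R_x(s_x)\,ds_P ,
\]
where $x$ runs over the three seams of $P$. Let $L_P=\sum_{x\in P}|E_x|$, so that $\sum_PL_P=L$.

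\begin{Lem}\label{lem:norm}
One has
\[
\int\|T_P^{\lo}\|^2\leq\zeta_n(1/4)^2M^{L_P},\qquad
\int\|T_P^{\hi}\|^2\leq Y^{-1/4}\,\zeta_n(1/4)^2M^{L_P}.
\]
\end{Lem}

\begin{proof}
Decompose the three representations $R_x$ into orthogonal irreducible summands. Then $\|T_P^*\|^2$ is a sum of terms $\|\widehat f(\nu,y_P)\|^2$, counted with multiplicity, and Lemma~\ref{lem:double} applies to each of them. The integrals $\int\xi\xi'\nu_i$ are multiplicities in a tensor product. They are nonnegative, and they vanish unless $\xi(1)\xi'(1)\geq\nu_i(1)$. Therefore
\[
\int\|T_P^*\|^2\leq\sum_{\xi,\xi'}\frac1{\xi(1)\xi'(1)}\prod_{x\in P}\int\xi\,\xi'\,\eta_x ,
\]
and for $*=\hi$ the sum may be restricted to $\xi(1)\xi'(1)>Y$.

From $\|\xi\|_2=1$ and $|\xi|\leq\xi(1)$, we get $\|\xi\|_{12/5}\leq\xi(1)^{1/6}$. By H\"older's inequality and \eqref{eq:eta},
\[
\int\xi\,\xi'\,\eta_x\leq\big(\xi(1)\xi'(1)\big)^{1/6}M^{|E_x|}.
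\]
The term indexed by $(\xi,\xi')$ is thus at most $(\xi(1)\xi'(1))^{-1/2}M^{L_P}$, and both bounds follow.
\end{proof}

\subsection{Proof of Theorem \ref{th:char}}

We need a known extension of the Cauchy--Schwarz inequality \cite{Fin}. If each of finitely many variables occurs in exactly two of the functions $F_P$, then, for any product measure,
\begin{equation}\label{eq:CS}
\Big|\int\prod_PF_P\Big|\leq\prod_P\|F_P\|_2 ,
\end{equation}
each norm being taken in the variables of that function. To prove it, multiply two of the functions and integrate out their common variables. The result has norm at most the product of the two norms, and one continues by induction.

Replace each $f$ in \eqref{eq:integral} by $f^{\lo}+f^{\hi}$ and expand. This gives $2^{2g-2}$ terms.
\medskip

\noindent\emph{Terms containing a factor $f^{\hi}$.} Fix $y$, expand $W$ in coordinates and integrate over $s$. We obtain a contraction of the tensors $T_P^*(y_P)$, with an orthogonal matrix at each corner. Absorb each of these matrices into one of the two adjacent tensors, which does not change its norm. By the definition of a seam path, the two ends of a corner lie in \emph{different} pairs of pants. So \eqref{eq:CS}, for the counting measure, bounds the contraction by $\prod_P\|T^*_P(y_P)\|$.

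Each half-cuff also belongs to exactly two pairs of pants. We can therefore apply \eqref{eq:CS} again, to the integral over $y$. By Lemma~\ref{lem:norm}, the term has modulus at most
\begin{equation}\label{eq:hi}
\zeta_n(1/4)^{2g-2}\,M^{L/2}\,Y^{-1/8}.
\end{equation}

\noindent\emph{The term containing only factors $f^{\lo}$.} It equals
\[
\iint\prod_Pf(u_P,y_P)\bigg[\sum_{(\nu_x)}\ \prod_x\nu_x(1)\int W(s,y)\prod_x\nu_x(s_xu_x^{-1})\,ds\bigg]du\,dy ,
\]
where each seam $x$ receives an irreducible character $\nu_x$ of degree at most $Y$.

The words $w_j$ have length at least $2$. Together with the $r$ one-letter words $x$, they still form an admissible family. So Proposition~\ref{prop:free} applies to the inner integral, with a maximal degree at least $D$ and with
\[
K=\prod_x\int\eta_x\nu_x\leq\prod_x\|\eta_x\|_2\leq M^L .
\]
Put $c_0=1/(128(L+r)^2)$. The sum of the degrees which do not exceed $Y$ is at most $Y^2\zeta_n(1)$. The function $\prod_Pf$ is nonnegative and has integral $Z$. Hence the term has modulus at most
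\begin{equation}\label{eq:lo}
Z\,\big(Y^2\zeta_n(1)\big)^r\cdot2\sqrt{L+r}\;M^{3L/2}D^{-c_0}.
\end{equation}

Choose $Y=D^{c_0/(4r)}$, add up the bounds \eqref{eq:hi} and \eqref{eq:lo}, and divide by $Z\geq1$. By \eqref{eq:LS}, $\zeta_n(1/4)$ and $\zeta_n(1)$ are bounded in $n$. We obtain Theorem~\ref{th:char} with $c=c_0/(32r)$.\qed

\section{Link between Theorems \ref{th:char} and \ref{th:main}}\label{sect:link}

For an arbitrary character, the factor $M^{3L/2}$ can outweigh $D^{-c}$. We show that this does not happen for the characters which detect permutations with few cycles. We refer to \cite{Mac} for standard facts on the characters $\chi^\lambda$.

With the constants of Theorem~\ref{th:char}, put
\[
p=6L,\qquad\delta=\frac{c}{8(2k+3L)},\qquad\eps=\frac{\delta}{2p},\qquad d=\lfloor n^\eps\rfloor,\qquad T=\lfloor n^\delta\rfloor .
\]

\subsection{Thin partitions and colored permutations}

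Call $\lambda\vdash n$ \emph{thin} if $\lambda_{d+1}\leq d$, that is, if its diagonal has at most $d$ boxes. A border strip contains at most one diagonal box. By the Murnaghan--Nakayama rule, $\chi^\lambda(\mu)=0$ when $\mu$ has at most $d$ parts and $\lambda$ is not thin. Define the \emph{level} of $\lambda$ by
\[
t(\lambda)=\min\big(T,\ n-\max(\lambda_1,\lambda'_1)\big).
\]
Only the trivial character and the sign have level $0$.

\begin{Lem}\label{lem:thin}
Let $n$ be large enough and $1\leq t\leq T$.
\begin{enumerate}
\item If $t(\lambda)=t$, then $\chi^\lambda(1)\geq n^{t/4}$.
\item There are at most $n^{\delta t}$ thin partitions of level at most $t$. Each of them satisfies $\|\chi^\lambda\|_p\leq n^{2\delta t}$, and $|\chi^\lambda(\mu)|\leq n^{\delta t}$ whenever $\mu$ has at most $d$ parts.
\end{enumerate}
\end{Lem}

\begin{proof}
Transposition does not change $|\chi^\lambda|$. In the bounds on characters we may thus assume $\lambda_1\geq\lambda_1'$, so that $\lambda_1\geq\sqrt n$.

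For the first statement, choose a subdiagram of $\lambda$ made of the first row and $t$ other boxes. Write $1,\dots,t$ at the start of the first row. Any $t$ of the remaining $\lambda_1$ numbers can be placed in the lower boxes so as to give a standard tableau, and this tableau extends to $\lambda$. As $t\leq n^{1/4}$,
\[
\chi^\lambda(1)\geq\binom{\lambda_1}{t}\geq(\lambda_1/t)^t\geq n^{t/4}.
\]

For the second statement, note that $p$ is even. So $\|\chi^\lambda\|_p^p$ is the dimension of the space of invariants in the $p$-th tensor power of the representation.

Suppose first that $t<T$. A partition of level at most $t$ has at most $t$ boxes outside its first row, or outside its first column. There are at most $2^{t+1}$ such partitions. When $\lambda_1\geq n-t$, the representation occurs in the permutation representation on $t$-tuples. The number of orbits of $S_n$ on $pt$-tuples is at most $(pt)^{pt}$, so $\|\chi^\lambda\|_p\leq(pt)^t$. A border strip tableau of content $\mu$ is determined by its entries outside the first row, so $|\chi^\lambda(\mu)|\leq d^t$. These three bounds suffice as soon as $n^\delta\geq p$.

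Suppose now that $t=T$. A thin partition is determined by its first $d$ rows and its first $d$ columns, so there are at most $(n+1)^{2d}$ of them. A row or a column contains at most one box of a given hook length. Hence at most $2d$ border strips of a given size can be removed from any subdiagram of $\lambda$, and $|\chi^\lambda(\mu)|\leq(2d)^d$.

It remains to bound the norm. Put $\alpha=(\lambda_1,\dots,\lambda_d)$ and $\beta=(\lambda_{d+1},\lambda_{d+2},\dots)$. The Schur function $s_\lambda$ occurs in $s_\alpha s_\beta$, and hence in $h_\alpha e_{\beta'}$. So $\chi^\lambda$ is a constituent of a character induced from a linear character of a Young subgroup with at most $2d$ blocks. At a permutation $\sigma$, the induced character is bounded in modulus by $(2d)^{\mathrm{cyc}(\sigma)}$, the number of ways to color the cycles of $\sigma$ with $2d$ colors. With $q=(2d)^p$, we get
\[
\|\chi^\lambda\|_p^p\leq\int q^{\mathrm{cyc}(\sigma)}\,d\sigma=\binom{n+q-1}{n}\leq(n+1)^q .
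\]
All three quantities are therefore at most $(n+1)^q$. Since $q\leq2^pn^{\delta/2}$, this is at most $n^{\delta T}$ for large $n$.
\end{proof}

\subsection{An easy lemma on signs}

\begin{Lem}\label{lem:sign}
For $\gamma\in\Gamma$, the mean of $\sgn\varphi(\gamma)$ equals $1$ if $\gamma$ is zero in $H_1(\Sigma;\ZZ/2)$, and is $O(n^{-2})$ otherwise.
\end{Lem}

\begin{proof}
The homomorphism $\sgn\circ\,\varphi$ factors through $H_1(\Sigma;\ZZ/2)$, which gives the first case. The mapping class group acts on this space through the whole symplectic group \cite{FM}, and hence transitively on nonzero classes. In the second case we may thus take $\gamma=a_1$.

By Schur's lemma, $\int\xi([a,b])\,db=\xi(a)^2/\xi(1)$, and the average of $\rho_\xi([a,b])$ over $a$ and $b$ is $\xi(1)^{-2}\Id$. Expanding the function $\reg$ at the defining relation of $\Gamma$, we find
\[
\zeta_n(2g-2)\;\EE\sgn\varphi(a_1)=\sum_\xi\xi(1)^{2-2g}\int\sgn\cdot\,\xi^2 .
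\]
The last integral is $1$ if $\xi=\sgn\cdot\,\xi$, and $0$ otherwise. For $n\geq2$ the two linear characters do not contribute. So the sum lies between $0$ and $\zeta_n(2)-2$, which is $O(n^{-2})$ by \eqref{eq:LS}.
\end{proof}

\subsection{From characters to cycle types}

\begin{proof}[Proof of Theorem \ref{th:main}]
By orthogonality of characters,
\begin{multline*}
z_{\mu^1}\cdots z_{\mu^k}\ \PP\big(\varphi(\gamma_j)\text{ has type }\mu^j\text{ for all }j\big)\\
=\sum_{\lambda^1,\dots,\lambda^k}\ \prod_j\chi^{\lambda^j}(\mu^j)\cdot\EE\prod_j\chi^{\lambda^j}(\varphi(\gamma_j)).
\end{multline*}
Only thin partitions contribute. We sort the terms according to $t=\max_jt(\lambda^j)$.

The terms with $t=0$ are indexed by the set $J$ of indices at which the character is the sign. By Lemma~\ref{lem:sign} and compatibility, such a term equals $1$ if $J$ is a parity relation, and is $O(n^{-2})$ otherwise. Their sum is $\kappa+O(n^{-2})$.

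Now let $t\geq1$. By Lemma~\ref{lem:thin}, there are at most $n^{k\delta t}$ terms. In each of them, the product of character values has modulus at most $n^{k\delta t}$. Moreover, Theorem~\ref{th:char} applies with $M\leq n^{2\delta t}$ and $D\geq n^{t/4}$. The sum of all terms with $t\geq1$ therefore has modulus at most
\[
C\sum_{t\geq1}n^{(2k+3L)\delta t-ct/4}=C\sum_{t\geq1}n^{-ct/8}=O(n^{-c/8}).
\]
As $\eps\leq c/8$, the theorem follows.
\end{proof}

\begin{Rem}
Surfaces with boundary have free fundamental groups, and for them no gluing is needed. Proposition~\ref{prop:free}, in which $K\leq M^L$, takes the place of Theorem~\ref{th:char}, and the error term of Lemma~\ref{lem:sign} vanishes for $n\geq2$. So Theorem~\ref{th:main} holds in that setting too. Let us apply it to the pair of pants, with an admissible family $(x,y,w)$ in the free group on $x$ and $y$. For odd $n$, it shows that the value of $w$ at two independent uniform long cycles is long with probability $(2+O(n^{-\eps}))/n$. For $w=xy$, this is the asymptotic form of the value $2/(n+1)$ from which we started.
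\end{Rem}

\end{document}
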